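\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Rm}{{\mathbb R}}
\newcommand{\Hs}{{\mathcal H}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Morawetz Estimates along Segments and Scattering of Non-radial Energy Sub-critical Waves without Weights\footnote{MSC classes: 35L71, 35L05}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the defocusing wave equation $\partial_t^2u-\Delta u=-|u|^{p-1}u$ in three space dimensions with $4\le p<5$. We prove that data in the critical Sobolev space lead to a global scattering solution as soon as their non-radial part also lies in $\dot H^s\times\dot H^{s-1}$ for some $s<(p-1)/4$. No weight, symmetry, smallness or a priori bound is assumed, and the energy may be infinite. We also show that every finite-energy solution scatters away from frequency zero. The main tool is a Morawetz estimate along the segment joining two points where the solution concentrates.
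\end{abstract}

\section{Introduction}

This paper is about the long time behaviour of real-valued solutions to
\[
\left\{\begin{array}{ll}\partial_t^2u-\Delta u=-|u|^{p-1}u,&(t,x)\in\Rm\times\Rm^3;\\ (u,u_t)|_{t=0}=(u_0,u_1).&\end{array}\right.\quad(CP1)
\]
Write $\Hs^\sigma=\dot H^\sigma\times\dot H^{\sigma-1}(\Rm^3)$. The scaling of the equation preserves the norm of $\Hs^{s_p}$, where $s_p=\frac32-\frac2{p-1}$. The local theory in this space is due to Lindblad and Sogge \cite{ls}. When it is finite, the energy
\[
E(u,u_t)=\int_{\Rm^3}\Big(\frac12|\nabla u|^2+\frac12|u_t|^2+\frac1{p+1}|u|^{p+1}\Big)dx
\]
is conserved. For $p<5$ it does not control the critical norm, and the following problem is open.

\begin{conjecture}\label{conj}
If $3<p<5$, all data in $\Hs^{s_p}$ give global solutions that scatter as $t\to\pm\infty$.
\end{conjecture}

\noindent Earlier work adds a hypothesis either on the solution or on the data.

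\paragraph{A priori estimate} A solution which stays bounded in $\Hs^{s_p}$ is global and scatters. For $3<p<5$ this was proved by Shen \cite{shen2} in the radial case and by Dodson, Lawrie, Mendelson and Murphy \cite{dlmm} in general.

\paragraph{Stronger assumptions on initial data}
\begin{itemize}
\item Most results assume that a weighted energy is finite:
\begin{equation}\label{weight}
\int_{\Rm^3}(1+|x|)^\kappa\left(|\nabla u_0|^2+|u_1|^2+|u_0|^{p+1}\right)dx<\infty.
\end{equation}
The conformal conservation law \cite{gv1} corresponds to $\kappa=2$. Table \ref{tab} lists later improvements, starting with the theorem of Shen \cite{source} which we extend here.
\item Dodson \cite{dod1} proved Conjecture \ref{conj} for radial data. In \cite{dod2} he studied non-radial data in a critical Besov space built on $L^1$.
\end{itemize}

\begin{table}[h]
\caption{Scattering under assumption \eqref{weight} for $3<p<5$}\label{tab}
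\begin{center}
\begin{tabular}{|c|c|c|c|}\hline
Shen \cite{source}&Shen \cite{shen4}&Yang \cite{yang}&Shen \cite{shen5}\\ \hline
$\kappa>\frac{3(5-p)}{p+3}$, radial&$\kappa>\frac{5-p}{p+1}$, radial&$\kappa>1$, non-radial&$\kappa>\frac{5-p}2$, non-radial\\ \hline
\end{tabular}
\end{center}
\end{table}

\paragraph{Main Result} Each of these assumptions on the data requires symmetry or spatial localisation. We remove both requirements when $p\ge4$.

\begin{theorem}\label{main}
Let $4\le p<5$ and $0<s<\frac{p-1}4$. Assume that $(u_0,u_1)=f_1+f_2$, where $f_1\in\Hs^{s_p}$ is radial (possibly zero) and $f_2\in\Hs^{s_p}\cap\Hs^s$ is arbitrary. Then the solution $u$ to (CP1) is global and belongs to $L^{2(p-1)}(\Rm\times\Rm^3)$. There are pairs $(u_0^\pm,u_1^\pm)$ such that
\[
\lim_{t\to\pm\infty}\left\|(u(t),u_t(t))-\mathbf S_L(t)(u_0^\pm,u_1^\pm)\right\|_{\Hs^\sigma}=0
\]
for every $\sigma\in(0,1]$ with $(u_0,u_1)\in\Hs^\sigma$. Here $\mathbf S_L$ denotes the free wave group.
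\end{theorem}

For example, all data in $H^1\times(L^2\cap\dot H^{-1/2})$ scatter. The proof also gives a result which needs nothing but a finite energy.

\begin{theorem}\label{second}
Let $4\le p<5$ and let $u$ be a finite-energy solution to (CP1). There are $(u_0^\pm,u_1^\pm)\in\Hs^1$ such that for every $N>0$
\[
\lim_{t\to\pm\infty}\left\|P_{>N}\left[(u(t),u_t(t))-\mathbf S_L(t)(u_0^\pm,u_1^\pm)\right]\right\|_{\Hs^1}=0.
\]
\end{theorem}

\begin{remark}
Data satisfying \eqref{weight} with $\kappa\le2$ lie in $\Hs^\sigma$ for $1-\kappa/2<\sigma\le1$, see \cite{source}. Hence for $4\le p<5$ Theorem \ref{main} contains the radial scattering theorems of \cite{source} and \cite{dod1}. It also contains the non-radial ones of \cite{yang} and \cite{shen5}, because $\kappa>\frac{5-p}2$ means $1-\frac\kappa2<\frac{p-1}4$.
\end{remark}

\begin{remark}
We do not prove Conjecture \ref{conj} in full. The range $3<p<4$ is not treated. For $p\ge4$ a condition remains on the low frequencies of the non-radial part; the gap $s_p-\frac{p-1}4$ is at most $\frac1{12}$ and tends to zero as $p\to5$. The radial data outside $\Hs^{s_p}$ allowed in \cite{shen4} are not covered by Theorem \ref{main}.
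\end{remark}

\paragraph{Notations}
\begin{itemize}
\item We write $z=(t,x)$, $\partial=(\partial_t,\nabla)$, $\Box=\partial_t^2-\Delta$, $f[t]=(f(t),f_t(t))$, $F(u)=|u|^{p-1}u$ and $V(u)=|u|^{p+1}/(p+1)$. We put $\kappa_p=\frac{5-p}{p-1}=2(1-s_p)$. The norm $\|\cdot\|_2$ is taken in space-time.
\item The spatial multiplier $P_{\le N}$ has a smooth symbol equal to $1$ for $|\xi|\le N$ and to $0$ for $|\xi|\ge2N$. We set $P_{>N}=1-P_{\le N}$, $f_N=P_Nf=(P_{\le N}-P_{\le N/2})f$ and $|f|_N=|f_N|+N^{-1}|\partial f_N|$. The numbers $M,N,\lambda$ are dyadic. Convolution with $k_N(x)=N^3\langle Nx\rangle^{-20}$ is in space.
\item Implicit constants, and small constants $c>0$ which vary from line to line, may depend on $p$ and $s$. They never depend on the length of a time interval.
\end{itemize}

\section{Motivation}

For $0<\sigma\le1$ let
\[
\|f\|_{Z^\sigma}=\|f[0]\|_{\Hs^\sigma}+\|\Box f\|_{L^{2/(1+\sigma)}L^{2/(2-\sigma)}}.
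\]
The Strichartz estimates \cite{gv2} state that
\begin{equation}\label{str}
\sup_t\|f[t]\|_{\Hs^\sigma}+\||D|^jf\|_{L^qL^r}\lesssim\|f\|_{Z^\sigma}
\end{equation}
whenever $\frac1q+\frac1r\le\frac12$, $r<\infty$ and $\frac1q+\frac3r=\frac32-\sigma+j$. We use two standard consequences. The first follows from the choice $(q,r)=(\frac2\sigma,\frac2{1-\sigma})$ and H\"older's inequality. The second follows from the first if $\sigma<1$. If $\sigma=1$ one uses $\||D|^{1/2}F(u)\|_{L^{4/3}}\lesssim\||u|^{p-1}\|_2\||D|^{1/2}u\|_{L^4}$.

\begin{proposition}\label{lin}
(a) If $0<\sigma<1$ and $U\in L^2(\Rm^4)$, the solution to $\Box f=Uf$ satisfies $\|f\|_{Z^\sigma}\le C(\sigma,\|U\|_2)\|f[0]\|_{\Hs^\sigma}$.

(b) A solution to (CP1) with data in $\Hs^{s_p}\cap\Hs^\sigma$, $0<\sigma\le1$, which belongs to $L^{2(p-1)}(\Rm^4)$ scatters in $\Hs^\sigma$.
\end{proposition}

So we need to bound the $L^{2(p-1)}$ norm. We split $u$ into a compactly supported piece $v$ of finite energy and a small remainder. The difficulty is that the remainder has no decay rate, so it may feed energy into $v$ at any place and time. We therefore need estimates which are translation invariant and uniform in time.

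Section \ref{sec3} bounds the size of the set where the local invariant mass $(\text{energy}^2-|\text{momentum}|^2)^{1/2}$ exceeds a threshold. The idea is that four bounded Morawetz functionals separate any two distant, causally related points of this set. Section \ref{sec4} shows that outside such sets the non-linearity acts as a small potential. Section \ref{sec5} deduces that $v$ absorbs only a small fraction of its own energy. Section \ref{sec6} applies this fact in many Lorentz frames to control the energy of $v$ on hyperboloids.

Several ideas are borrowed. The splitting goes back to Bourgain \cite{bou} and Kenig, Ponce and Vega \cite{kpv}. Hyperbolic coordinates were used for radial solutions in \cite{shen3,dod1}. The multiplier is a variant of Morawetz's \cite{mor}. Testing a conserved tensor against convex functions, and repairing its divergence by extra particles, is inspired by Serre \cite{serre1,serre2}. Section \ref{sec4} is a form of Kato smoothing \cite{kato}. The recursion over frequencies is modelled on Dodson's long time Strichartz estimates \cite{dod3}; a related induction for the Schr\"odinger equation appears in Su and Zhao \cite{sz}.

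\section{A Morawetz Estimate along Segments}\label{sec3}

Fix an even function $\chi=\chi_1(t)\chi_2(x)\ge0$ of integral one which is positive for $|z|\le3$. We take $\chi_1\in C_c^\infty(-4,4)$ and a Schwartz function $\chi_2$ with Fourier support in $|\xi|\le1/100$. Given a compact interval $I$, write $\overline f=\chi*(1_If)$.

In this section and the next, $a$ is a function on $I\times\Rm^3$ with spatial Fourier support in $|\xi|\le2$, and $g=\Box a+F(a)$. For a small $\delta>0$ we assume
\begin{equation}\label{H}
\sup_{t\in I}E(a[t])+\|\overline{g\,\partial a}\|_{L^1(\Rm^4)}+\Gamma(\infty)\lesssim\delta^2,\qquad
\Gamma(t)=\int_{-\infty}^t\sup_{x_0}\int\frac{|\overline{ga}|(t',x)}{\langle x-x_0\rangle}\,dx\,dt'.
\end{equation}
Bernstein's inequality gives $|a|+|\partial a|\lesssim\delta$.

\paragraph{A conserved tensor} For $\xi=(\xi_0,\xi')\in\Rm^4$ and $V\ge0$ put
\[
\Lambda=\tfrac12(\xi_0^2-|\xi'|^2)-V,\qquad T(\xi,V)=\xi\otimes\xi+\Lambda\,\mathrm{diag}(-1,1,1,1).
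\]
The stress tensor $T[a]$ is obtained with $\xi=(a_t,-\nabla a)$ and $V=V(a)$, and its divergence is $g\xi$. Including the endpoint terms, $\mathrm{div}\,\overline{T[a]}$ has $L^1$ norm $O(\delta^2)$. Write it as $\sum_if_in_i$, where $n_i=(1,\omega_i)$, $|\omega_i|=1$, is a fixed basis of null vectors. Define
\[
\mathcal T=\overline{T[a]}+\sum_id_i\,n_i\otimes n_i,\qquad d_i(z)=\int_0^\infty\left[f_i^+(z+rn_i)+f_i^-(z-rn_i)\right]dr.
\]
The tensor $\mathcal T$ is Lipschitz and divergence free. It is a positive superposition of tensors $T(\xi,V)$, and the added ones have $\Lambda=V=0$. Let $e=\mathcal T^{00}$ and $J=(\mathcal T^{0j})_{j=1}^3$. Then $\int e\,dx\lesssim\delta^2$.

All $T(\xi,V)$ satisfy the dominant energy condition, so the usual flux inequalities hold for $\mathcal T$. First, if $|\omega|\le1$, then $e-\omega\cdot J\ge0$ and
\begin{equation}\label{fsp}
\int_{B(x,r)}(e-\omega\cdot J)(t)\le\int_{B(x,r+|t-t'|)}(e-\omega\cdot J)(t').
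\end{equation}
Second, the integral of $\overline{V(a)}+\overline{|La|^2}$ over a truncated light cone is bounded by a multiple of the energy on its base. Here $L$ is the generator of the cone, frozen at the point of integration. Third, the integral of $e$ over the graph $t=\phi(x)$ of a $\frac{10}{11}$-Lipschitz function is $O(\delta^2)$.

Let $\varrho=(\overline{a^2})^{1/2}$, so that $\varrho^{p+1}\le\overline{|a|^{p+1}}$. H\"older's inequality gives, for $r\ge1$,
\begin{equation}\label{hold}
\int\frac{\varrho^2\,dx}{r^2+|x-x_0|^2}\lesssim r^{-\frac{5-p}{p+1}}\le r^{-\kappa_p/2}.
\end{equation}
Let $I'$ be the set of times in $I$ at distance at least $4$ from $\partial I$. Expanding $\Box(a^2)$, we find on $I'\times\Rm^3$
\begin{equation}\label{virial}
\overline\Lambda=\tfrac14\Box\varrho^2+\tfrac{p-1}2\overline{V(a)}-\tfrac12\overline{ga}.
\end{equation}

\paragraph{Counting concentration points} For $R\ge1$ and $z=(t,x)$ define
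\[
(E_z,J_z)=\int_{B(x,10R)}(e,J)(t),\qquad \mathfrak m_R(z)=(E_z^2-|J_z|^2)^{1/2}.
\]

\begin{proposition}\label{count}
There is a constant $C_1$ with the following property. If $C_1R^{-\kappa_p/2}\le m^2\le1$ and $\Omega=\{z\in I\times\Rm^3:\mathfrak m_R(z)\ge m\}$, then for all $y\in\Rm^3$
\[
\iint_\Omega|\nabla a(t,x+y)|^2\,dx\,dt\lesssim\delta^2(R+|y|)\,m^{-5}.
\]
\end{proposition}

\begin{proof}
Put $\nu=R^{-\kappa_p/2}$, which is small.

\emph{Step 1. The multiplier.} Let $z_1,z_2\in I'\times\Rm^3$ satisfy $t_2-t_1\ge R$ and $x_2-x_1=\beta(t_2-t_1)$ with $|\beta|\le\frac{11}{10}$. For $t_1\le t\le t_2$ define
\[
y=x-x_1-\beta(t-t_1),\qquad\ell=R+\nu\min(t-t_1,t_2-t),\qquad\psi=(\ell^2+|y|^2)^{1/2}.
\]
On each half of $[t_1,t_2]$ the vector $Z=(\ell,y)$ is an affine function of $z$, and
\[
T(\xi,V)^{\mu\mu'}\partial_\mu\partial_{\mu'}\psi=\psi^{-3}|Z\wedge(\xi\cdot\partial)Z|^2+(\Delta\psi-\psi_{tt})\Lambda .
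\]
We have $\Delta\psi-\psi_{tt}\ge(2-|\beta|^2-\nu^2)/\psi\ge1/(2\psi)$. Moreover
\begin{align*}
|Z\wedge(\xi\cdot\partial)Z|^2&\ge\tfrac12\ell^2|\xi'-\beta\xi_0|^2-\nu^2|y|^2\xi_0^2,\\
|\xi'-\beta\xi_0|^2&=(1+|\beta|^2)T^{00}-2\beta_jT^{0j}+(|\beta|^2-1)\Lambda-2V.
\end{align*}
We keep only the fraction $2c_0R^4\ell^{-2}\psi^{-2}\le1$ of the wedge term, with $c_0$ small. Set
\[
\phi=\Delta\psi-\psi_{tt}+c_0(|\beta|^2-1)R^4\psi^{-5},\qquad e_\beta=(1+|\beta|^2)e-2\beta\cdot J\ge0.
\]
By superposition,
\[
\mathcal T^{\mu\mu'}\partial_\mu\partial_{\mu'}\psi\ge c_0R^4\psi^{-5}\big(e_\beta-2\overline{V(a)}\big)+\phi\overline\Lambda-C\nu^2R^4\ell^{-5}e.
\]
Here $\phi\sim\psi^{-1}$ and $|\partial^j\phi|\lesssim\psi^{-1-j}$. The space-time integral of the last term is $O(\nu)$.

Now insert \eqref{virial} and move $\Box$ onto $\phi$. Young's inequality gives
\[
\big(\tfrac{p-1}2\phi-2c_0R^4\psi^{-5}\big)\overline{V(a)}+\tfrac14\varrho^2\Box\phi\ge c\psi^{-1}\varrho^{p+1}-C\psi^{-3}\varrho^2\ge-C\psi^{-4-\kappa_p}.
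\]
The growth of $\ell$ makes this error integrable, whatever the length of the segment:
\[
\iint\psi^{-4-\kappa_p}\lesssim\int\ell^{-1-\kappa_p}dt\lesssim\nu^{-1}R^{-\kappa_p}=\nu.
\]
Thus on each half of $[t_1,t_2]$ the quantity
\[
\int(e\psi_t+J\cdot\nabla\psi)\,dx-\frac14\int(\phi\,\partial_t\varrho^2-\phi_t\varrho^2)\,dx+C\Gamma(t)
\]
increases by at least $c_0\iint R^4\psi^{-5}e_\beta-C\nu$. Replacing $\ell'=\pm\nu$ by $0$ in its definition changes it by $O(\nu)$, in view of \eqref{hold}. In particular the jump at the midpoint is $O(\nu)$.

After this replacement its value at $t_i$ has the form
\[
\mathcal M(z_i,\beta)=Y_0(z_i)-\beta\cdot Y(z_i)+\Theta(z_i,\beta),\qquad
(Y_0,Y)(z)=\int\frac{(y\cdot J,\;y\,e)(t,x+y)}{(R^2+|y|^2)^{1/2}}\,dy.
\]
The functions $Y_0,Y,\Theta$ are bounded. By \eqref{hold} and $|\partial_t\varrho^2|\le2\varrho\,(\overline{a_t^2})^{1/2}$, the function $\Theta$ is Lipschitz in $\beta$ with constant $O(\nu^{1/2})$. Finally we apply \eqref{fsp} on the intervals of length $R/2$ next to $t_1$ and $t_2$, and obtain
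\begin{equation}\label{pair}
\mathcal M(z_2,\beta)-\mathcal M(z_1,\beta)\ge c\sum_{i=1,2}\left[(1+|\beta|^2)E_{z_i}-2\beta\cdot J_{z_i}\right]-C\nu.
\end{equation}

\emph{Step 2. Counting.} For $z\in\Omega$ let $\beta_z=J_z/E_z$. Since $E_z\lesssim1$,
\[
(1+|\beta|^2)E_z-2\beta\cdot J_z=E_z|\beta-\beta_z|^2+\mathfrak m_R(z)^2/E_z\gtrsim m^2+m|\beta-\beta_z|.
\]
Divide the range of $Y$ into $O(m^{-3})$ cubes of side $c_1m$. If $Y(z)$ lies in the cube with centre $Y^*$, put $\mathcal M^*(z)=\mathcal M(z,\beta_z)+\beta_z\cdot Y^*$. This differs from $\mathcal M(z,\beta)+\beta\cdot Y^*$ by $O\big((c_1m+\nu^{1/2})|\beta-\beta_z|\big)$. Take $c_1$ small and $C_1$ large. If $z_1,z_2\in\Omega$ are as in Step 1 and belong to the same cube, \eqref{pair} then yields
\[
\mathcal M^*(z_2)-\mathcal M^*(z_1)\ge cm^2.
\]

Since $\mathcal M^*$ is bounded, $\Omega\cap(I'\times\Rm^3)$ splits into $O(m^{-5})$ classes, none of which contains such a pair. Any two points of one class satisfy $|t-t'|\le R+\frac{10}{11}|x-x'|$. The class therefore lies within time $R$ of the graph of $x\mapsto\inf_{z'}(t'+\frac{10}{11}|x-x'|)$, the infimum being over the class. The integral of $e$ over the class is thus $O(\delta^2R)$. The times in $I\setminus I'$ contribute $O(\delta^2)$, so $\iint_\Omega e\lesssim\delta^2Rm^{-5}$.

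By \eqref{fsp}, $\mathfrak m_{R+|y|+1}\ge m$ on the unit neighbourhood of $\Omega+(0,y)$. We apply the last bound with this larger radius and use $\overline{|\nabla a|^2}\le2e$. The part of the neighbourhood outside $I\times\Rm^3$ again contributes $O(\delta^2)$.
\end{proof}

\section{A Smoothing Estimate}\label{sec4}

Let $U_N(t)=N^{-1/2}\widetilde P_Ne^{it|D|}$, where $\widetilde P_N$ has a smooth radial annular symbol equal to $1$ on $N/2\le|\xi|\le2N$. For a bounded function $h\ge0$ on $I\times\Rm^3$ define
\[
\mathsf A_N(h)=N^{-1}\sup k_N*h^2,\qquad\mathsf B(h)=\sup_{C}\int_Ch^2,\qquad\mathsf C_N(h)=\sup_{\|f\|_{L^2(\Rm^3)}=1}\|hU_N(t)f\|_2,
\]
where $C$ runs over all light cones. Fix a small $\eps_1=\eps_1(p)>0$ and put
\[
[h]_N=\inf\Big\{\sum_j\mathsf C_N(h_j)^{1-\eps_1/4}\big(\mathsf A_N(h_j)\mathsf B(h_j)\big)^{\eps_1/16}:\ h\le\sum_jh_j\Big\}.
\]
This quantity is subadditive and invariant under spatial translations.

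\begin{lemma}\label{kato}
Assume $0\in I$.
\begin{itemize}
\item[(i)] $\mathsf C_N(h)\lesssim[h]_N\lesssim(\mathsf A_N(h)\mathsf B(h))^{1/4}$.
\item[(ii)] $\|h|f|_N\|_2\lesssim[h]_NN^{1/2-\sigma}\|f\|_{Z^\sigma}$ for $0<\sigma\le1$.
\item[(iii)] Suppose $f_N[0]=0$ and $|\Box f_N|\le k_N*\sum_jh_jG_j$. Put $\mathfrak s=\sum_j[h_j]_N\|G_j\|_2$. Then
\[
\|h|f|_N\|_2\lesssim[h]_N\mathfrak s,\qquad\|\partial f_N\|_{L^\infty L^2}+N^{\frac{5-p}{2p}}\|f_N\|_{L^pL^{2p}}\lesssim N^{1/2}\mathfrak s.
\]
\end{itemize}
\end{lemma}

\begin{proof}
The Cauchy--Schwarz inequality shows that $hU_N(t)$ has norm $O(\mathsf A_N(h)^{1/2})$ on $L^2(\Rm^3)$ at each time. For a fixed symbol $\mu$ smooth away from the origin, the kernel of $U_N(t)\mu(D/N)U_N(t')^*$ satisfies the standard bound
\begin{equation}\label{kernel}
|K(z-z')|\lesssim N|t-t'|^{-1}\big\langle N(|x-x'|-|t-t'|)\big\rangle^{-10}.
\end{equation}
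Foliating by cones gives $\int_{|t-t'|\ge r}|K(z-z')|h^2(z')dz'\lesssim\mathsf B(h)/r$.

Consider the operator on $L^2(I\times\Rm^3)$ with kernel $h(z)K(z-z')h'(z')1_{t'<t}$. Take a Whitney decomposition of $\{t'<t\}$ into dyadic squares. The squares of side $r$ are almost orthogonal, and together they contribute a norm at most a multiple of
\[
\min\Big\{r\big(\mathsf A_N(h)\mathsf A_N(h')\big)^{1/2},\ r^{-1}\big(\mathsf B(h)\mathsf B(h')\big)^{1/2},\ \mathsf C_N(h)\mathsf C_N(h')\Big\}.
\]
The second bound is Schur's test, and the third comes from factoring through $L^2(\Rm^3)$ on each square. The same holds for $t'>t$.

Summing the minimum of the first two bounds with $h=h'$ gives $\mathsf C_N^4\lesssim\mathsf A_N\mathsf B$, hence (i). Summing a geometric mean of this minimum and the third bound shows that the operator has norm $O([h]_N[h']_N)$. This proves the first estimate in (iii), because $\Box f_N$ is a superposition of functions dominated by translates of the $h_jG_j$. The other estimates follow from (i), \eqref{str}, duality and the Christ--Kiselev lemma \cite{ck}. That lemma permits the restriction to $t'<t$ whenever the time exponent of the source is smaller than that of the target, as it is in these cases.
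\end{proof}

We apply this to weights built from $a$. Let $a^*(t,x)$ be the supremum of the averages of $|a(t)|$ over the balls $B(x,r)$ with $r\ge1$. For dyadic $\lambda\lesssim\delta$ put
\[
W=(a^*)^{p-1},\qquad S_\lambda=\{\lambda/2<a^*\le\lambda\},\qquad h_\lambda=W^{1/2}1_{S_\lambda},\qquad K_\lambda=\lambda^{p-3-\eps_1}.
\]

\begin{lemma}\label{weights}
There are sets $B_\lambda\subset S_\lambda$ such that for all $N$
\begin{itemize}
\item[(a)] $[h_\lambda]_N\lesssim\lambda^c(K_\lambda/N)^{1/4}$ and $[|a_t|^{(p-1)/2}]_N\lesssim\delta^cN^{-1/4}$;
\item[(b)] $[h_\lambda1_{S_\lambda\setminus B_\lambda}]_N\lesssim\lambda^c$;
\item[(c)] $\|h_\lambda1_{B_\lambda}\,k_M*|a_M|\|_2\lesssim\delta K_\lambda^{-2.3}M^{-1.5}$ for $M\le K_\lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $l=\log(1/\lambda)$. Define $m$ and $R$ by $m^2=\lambda^{5-p+\eps_1}=C_1R^{-\kappa_p/2}$, and let $B_\lambda=S_\lambda\cap\{\mathfrak m_R\ge m\}$. Note that $R\sim\lambda^{-2(p-1)-2\eps_1/\kappa_p}$.

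(a) The average of $|a|$ over a ball of radius $r$ is $O(r^{-3/(p+1)})$. So only $O(l)$ dyadic radii $r\lesssim\lambda^{-(p+1)/3}\ll R$ matter on $S_\lambda$. By the inequalities of Chebyshev and Jensen, the measure of $S_\lambda$ on a piece $C$ of a light cone is at most a multiple of
\begin{equation}\label{cone}
l\,\lambda^{-p-1}\sup_{|y|\le R}\int_{C+(0,y)}\overline{|a|^{p+1}}.
\end{equation}
Hence $\mathsf B(h_\lambda)\lesssim l\lambda^{-2}$. Since $\mathsf A_N(h_\lambda)\lesssim\lambda^{p-1}/N$, the first claim follows from Lemma \ref{kato}(i).

Near a cone with generator $L$ we have $|a_t|^{p+1}\lesssim|La|^2+k_1*|a|^{p+1}$. Also $|a_t|^{p+1}\lesssim k_1*|a_t|^{p+1}$, by the Fourier support of $a$. So the flux bound gives $\sup_C\int_C|a_t|^{p+1}\lesssim1$. Treating the level sets of $|a_t|$ as above and summing gives the second claim.

(c) We have $(k_M*|a_M|)^2\lesssim M^{-2}k_M*|\nabla a|^2$. By Proposition \ref{count}, the square of the left hand side is at most a multiple of
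\[
\delta^2\lambda^{p-1}M^{-2}(R+M^{-1})m^{-5}\lesssim\delta^2K_\lambda M^{-3}\cdot\lambda^{p-1}Rm^{-5}.
\]
The last factor is $\lambda^{-(23-3p)/2-O(\eps_1)}$. Since $p\ge4$ we have $(23-3p)/2\le5.5(p-3)$. So this factor is $O(K_\lambda^{-5.6})$ when $\eps_1$ is small, which gives (c).

(b) By (a) we may assume $N\le1$. The maximal theorem in $L^{p+1}$ gives $\int_{B(x,r)}(a^*)^2\lesssim r^{2-\frac{5-p}{p+1}}$. Since $h_\lambda^2\lesssim\lambda^{p-3}(a^*)^2$,
\begin{equation}\label{AB}
\mathsf A_N(h_\lambda)\mathsf B(h_\lambda)\lesssim l\,\lambda^{p-5}N^{\frac{5-p}{p+1}}.
\end{equation}
If $N\le R^{-5/6}$, then $N^{\frac{5-p}{p+1}}\le R^{-\kappa_p/2}\le m^2$ and we are done. So let $R^{-5/6}\le N\le1$.

We first bound the density
\[
\mathfrak h(z)=\sup_{r\ge1}r^{-2}\int_{B(x,r)}\varrho^2(t).
\]
By \eqref{hold}, $\mathfrak h\lesssim1$, and the radii $r\ge R$ contribute $O(m^2)$. Choose a unit vector $\omega$ with $\omega\cdot J_z=|J_z|$. We have $e-\omega\cdot J\ge\frac12|\nabla'\varrho|^2$, where $\nabla'$ is the gradient orthogonal to $\omega$. On concentric plane discs $D_r\subset D_R$,
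\[
r^{-2}\int_{D_r}\varrho^2\lesssim\log(2R/r)\int_{D_R}|\nabla'\varrho|^2+R^{-2}\int_{D_R}\varrho^2.
\]
We integrate over the planes orthogonal to $\omega$ and use \eqref{hold} again. Since $E_z-|J_z|\le\mathfrak m_R(z)^2/E_z$, this gives
\[
\mathfrak h(z)\lesssim l\,(E_z-|J_z|)+m^2\lesssim l\,m^2/E_z\qquad\text{on }S_\lambda\setminus B_\lambda.
\]
Hence $S_\lambda\setminus B_\lambda$ is a union of $O(l)$ sets $\Sigma$, on each of which $E_z\le\mathcal E$ and $\mathfrak h\lesssim lm^2/\mathcal E$ for some number $m^2\le\mathcal E\lesssim1$. Fix one such set and put $h=h_\lambda1_\Sigma$.

Let $I_1\subset I$ be an interval of length at most one, and suppose that $I_1\times B(x,r)$ contains a point $z_0\in\Sigma$, where $r\ge1$. The maximal theorem in $L^2$ gives, with $r'$ dyadic,
\[
\int_{I_1}\int_{B(x,r)}(a^*)^2\lesssim\sum_{r'\ge r}(r/r')^3\int_{I_1}\int_{B(x,4r')}a^2\lesssim r^2\mathfrak h(z_0).
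\]
Thus $N^{-1}\int_{I_1}k_N*h^2\,dt\lesssim l\lambda^{p-3}m^2/\mathcal E$ for all $x$. The kernel of $\widetilde P_Ne^{it|D|}$ is $O(k_N)$ for $|t|\le1$, so $\mathsf C_N(h1_{I_1})^2$ obeys the same bound.

Next, consider a piece of a cone of height at most $R$ and radius at most $2R$ which meets $\Sigma$. By \eqref{fsp} and \eqref{cone}, the integral of $h^2$ over it is $O(l\lambda^{-2}\mathcal E)$. We use this in \eqref{kernel} when $|t-t'|\le R$ and $\big||x-x'|-|t-t'|\big|\le R$. Elsewhere we use $\mathsf B(h)\lesssim l\lambda^{-2}$ and $(NR)^{-9}\le R^{-1}$.

Now cut time into intervals of length $r_0\ge1$. In the $TT^*$ argument, estimate equal and adjacent intervals by the bound for $\mathsf C_N(h1_{I_1})$, and the others by Schur's test. We get
\[
\mathsf C_N(h)^2\lesssim l\Big(r_0\frac{\lambda^{p-3}m^2}{\mathcal E}+\frac{\mathcal E}{\lambda^2r_0}+\frac1{\lambda^2R}\Big).
\]
The choice $r_0=\lambda^{-(p-1)/2}\mathcal E/m\ge1$ gives $\mathsf C_N(h)^4\lesssim l^2\lambda^{\eps_1}$. By \eqref{AB}, $\mathsf A_N(h)\mathsf B(h)\lesssim l\lambda^{-1}$. Hence $[h]_N^4\lesssim\lambda^{\eps_1/2}$, and summing over the sets $\Sigma$ proves (b).
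\end{proof}

\section{An Energy Absorbing Estimate}\label{sec5}

We shall write solutions as $u=v+w_1+w_2$ and assign to $v$ the following part of the non-linearity:
\[
G(v,w_1,w_2)=\frac{|v|^p}{|v|^p+|w_2|^p}\left[F(u)-F(w_1)\right],
\]
with $G=0$ if $v=w_2=0$. This function is locally Lipschitz, and
\begin{equation}\label{G}
\begin{gathered}
|G|\lesssim(|v|+|w_1|)^{p-1}|v|,\qquad|\partial_vG|\lesssim(|v|+|w_1|)^{p-1},\\
|F(u)-F(w_1)-G|\lesssim(|w_1|+|w_2|)^{p-1}|w_2|.
\end{gathered}
\end{equation}

\begin{proposition}\label{absorb}
Let $\frac7{10}\le s\le s_p$ and $\theta=(s_p-s)/\kappa_p$. Let $w_1,w_2$ be functions on $\Rm^4$ with $|\Box w_i|\lesssim|w_1|^p+|w_2|^p$. Assume that
\[
E(v[0])\le E,\qquad\|w_1\|_{Z^{s_p}}+E^\theta\|w_2\|_{Z^s}\le\eta,
\]
where $\eta>0$ is sufficiently small. Then the solution to $\Box v+G(v,w_1,w_2)=0$ is global and $\sup_tE(v[t])\lesssim E$. Moreover
\begin{equation}\label{small}
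\Big|\iint(\Box v+F(v))(X\cdot\partial v+\varphi v)\,dx\,dt\Big|\lesssim\eta^cE
\end{equation}
for every vector field $X$ and function $\varphi$ which are supported in a space-time ball of some radius $\rho$ and satisfy $\rho^j|\partial^jX|+\rho^{j+1}|\partial^j\varphi|\lesssim1$ for $0\le j\le3$.
\end{proposition}

\begin{proof}
Define $\delta$ by $\eta=\delta^{2+2\theta}$ and rescale so that $E=\delta^2$. Then $\|w_1\|_{Z^{s_p}}$ and $\|w_2\|_{Z^s}$ are at most $\delta^2$. By \eqref{str} and Bernstein's inequality, the following norms are $O(\delta^2)$:
\begin{itemize}
\item $P_{\le1}w_i$ in $L^\infty\Hs^1$, $L^\infty L^{p+1}$ and $L^pL^{2p}$, and $P_{>1}w_i$ in $L^\infty L^2$ and $L^3L^6$;
\item $w_1$ in $L^{p-1}L^{3(p-1)}$, and $w_i$ in $L^pL^{r_i}$ for some $r_i\in[p,2p]$.
\end{itemize}
In particular $|w_1|^{p-1}$ is small in $L^1L^3$. By \eqref{G}, the equation for $v$ is then locally well-posed in the energy space, with an existence time depending only on the energy. So a priori bounds suffice.

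\emph{Step 1. Set-up.} Let $u=v+w_1+w_2$ and
\[
a=P_{\le1}u,\qquad\zeta=P_{>1}u,\qquad b=P_{>1}v.
\]
Take $\chi_0\in C_c^\infty(-\frac12,\frac12)$ equal to $1$ near $0$, and put
\[
\Phi(a,\zeta)=\chi_0(\zeta/a)\left[F(a+\zeta)-F(a)\right],\qquad S=F(a)+\Phi(a,\zeta).
\]
We have $|\Phi|\lesssim|a|^{p-1}\min(|a|,|\zeta|)$ and
\[
\begin{gathered}
|\partial_\zeta\Phi|\lesssim|a|^{p-1},\qquad|\partial_a\Phi|\lesssim|a|^{p-2}|\zeta|,\\
|\Phi-F'(a)\zeta|\lesssim|a|^{p-2}\zeta^2,\qquad|F(u)-S|\lesssim|\zeta|^p.
\end{gathered}
\]
With $W$ as in Section \ref{sec4}, define
\[
\mathcal D=(W+|a_t|^{p-1})\zeta^2+\sum_{M\ge1/2}\ \sum_{M/4\le N\le4M}\big(|P_NF(a)|+1_{N\le4}|P_NS|\big)\,M\,k_M*|u|_M.
\]
This function is integrable over compact time intervals, since $F(a)\in L^\infty H^4$ there. We use a continuity argument on compact intervals $I\ni0$, with a large constant $C_0$ and the hypothesis
\begin{equation}\label{boot}
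\sup_IE(a[t])\le C_0\delta^2,\qquad\|\partial b\|_{L^\infty L^2}+\|b\|_{L^pL^{2p}}\le C_0\delta,\qquad\int_I\!\int\mathcal D\le\delta^2.
\end{equation}

Write $\Box v+S=\mathcal R$. Put $\mathfrak l=|b|+\sum_i|P_{\le1}w_i|$ and $\mathfrak w=\sum_i|P_{>1}w_i|$. Comparing both $G$ and $S$ with $F(u)$ gives $|\mathcal R|\lesssim\mathfrak l^p+\mathfrak w^p$. Estimating them separately gives $|\mathcal R|\lesssim1+\mathfrak l^p+|w_1|^{p-1}|v|$. We use the first bound where $\mathfrak w\le1$ and the second elsewhere. Then $|\mathcal R|\lesssim\mathfrak l^p+\mathfrak w^3+|w_1|^{p-1}|v|$, so $\|\mathcal R\|_{L^1L^2}\lesssim\delta^3$. By Bernstein's inequality the same bound holds for $\mathcal R'=P_{\le1}(\mathcal R+\Box w_1+\Box w_2)$.

We next verify \eqref{H}. We have $g=\Box a+F(a)=P_{>1}S-\Phi+\mathcal R'$, hence
\begin{align*}
g\,\partial a&=P_{>1}S\,\partial a+F(a)\partial\zeta-\partial(\zeta F(a))+\mathcal R'\partial a+O\big((W+|a_t|^{p-1})\zeta^2\big),\\
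ga&=aP_{>1}S-p\,\zeta F(a)+\mathcal R'a+O(W\zeta^2).
\end{align*}
After convolution with $\chi_2$, only comparable frequencies survive in the products $P_{>1}S\,\partial a$, $aP_{>1}S$, $F(a)\partial\zeta$ and $\zeta F(a)$. They are therefore $O(\chi_2*\mathcal D)$. The derivative in $\partial(\zeta F(a))$ is harmless after convolution with $\chi$, and its endpoint terms satisfy $\|\zeta F(a)\|_{L^\infty L^1}\lesssim\delta^{p+1}$. For $\mathcal R'a$ we use Hardy's inequality. Thus
\begin{equation}\label{force}
\sup_I|E(a[t])-E(a[0])|+\|\overline{g\,\partial a}\|_{L^1}+\|\overline{(g-\mathcal R')a}\|_{L^1}+\Gamma(\infty)\lesssim\int_I\!\int\mathcal D+\delta^3.
\end{equation}
So \eqref{H} holds and Lemma \ref{weights} applies.

\emph{Step 2. A pointwise bound.} Let $u_M^*=k_M*|u_M|$, $\mu_M=\min(M^4,M)$ and $\mu(M,N)=\min(1,\mu_M/\mu_N)$. We claim that
\begin{equation}\label{point}
|P_NS|\lesssim k_N*\Big(W\sum_M\mu(M,N)u_M^*\Big).
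\end{equation}
Since $p\ge4$, we may differentiate $F(f)$ four times, where $f=P_{\le N}a$. We get terms $F^{(j)}(f)\nabla^{\alpha_1}f\cdots\nabla^{\alpha_j}f$ with $\sum|\alpha_i|=4$. Decompose each differentiated factor dyadically and let $M$ be the highest frequency. The factor of frequency $M$ is $O(M^{|\alpha_i|}u_M^*)$, and each of the others sums to $O(M^{|\alpha_i|}a^*)$. Therefore
\begin{equation}\label{four}
|P_NF(P_{\le N}a)|\lesssim N^{-4}k_N*\Big(W\sum_{M\le\min(2N,2)}M^4u_M^*\Big).
\end{equation}
In addition, $|F(a)-F(P_{\le N}a)|+|\Phi(a,\zeta)-\Phi(a,P_{\le N}\zeta)|\lesssim W\sum_{M>N}u_M^*$. The remaining term $\Phi(a,P_{\le N}\zeta)$ vanishes for $N<1$. For $N\ge1$ its gradient is $O(W\sum_{2\le M\le2N}Mu_M^*)$. This proves \eqref{point}.

\emph{Step 3. Recursion over frequencies.} Let $W_M$ be $W$ restricted to the complement of $\bigcup_{K_\lambda>M}B_\lambda$. Then $W_M=W$ for $M\ge\frac14$. Parts (a) and (b) of Lemma \ref{weights} give
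\[
[W^{1/2}]_N\lesssim\delta^cN^{-1/4},\qquad[W_M^{1/2}]_N\lesssim\delta^c\big(1+\min(M,1)/N\big)^{1/4}.
\]
Define
\[
y_N=\sup_{x_0}\big\|W_N^{1/2}\,|u|_N(t,x+x_0)\big\|_2,\qquad
\omega_N=\begin{cases}N^{-3.8},&N\le1,\\N^{1/4-s},&N\ge1,\end{cases}\qquad\mathcal Y=\sup_N\frac{y_N}{\omega_N}.
\]
The number $\mathcal Y$ is finite, because $I$ is compact and $W$ is bounded.

We split $Wu_M^*=W_Mu_M^*+\sum_{K_\lambda>M}h_\lambda^21_{B_\lambda}u_M^*$. In the sum we have $u_M=a_M$, so Lemma \ref{weights} gives
\[
\begin{gathered}
\sum_{K_\lambda>M}\|h_\lambda1_{B_\lambda}u_M^*\|_2\lesssim\delta\,\omega_M,\\
\sum_{K_\lambda>M}[h_\lambda]_N\|h_\lambda1_{B_\lambda}u_M^*\|_2\lesssim\delta^{1+c}(M/N)^{1/4}\omega_M.
\end{gathered}
\]
In particular $\|W^{1/2}u_M^*\|_2\lesssim(\mathcal Y+\delta)\omega_M$. Since $3.8<4$ and $0<s-\frac14<1$,
\[
\sum_M\mu(M,N)\big(1+\min(M,1)/N\big)^{1/4}\omega_M\lesssim\omega_N.
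\]
For $N\le1$ we insert the splitting in \eqref{point}. For $N\ge1$ we use the single weight $W^{1/2}$. In both cases $P_NS$ is a source as in Lemma \ref{kato}(iii), with constant
\[
\mathfrak s_N\lesssim\delta^c(\mathcal Y+\delta)\min(1,N^{-1/4})\,\omega_N.
\]
Lemma \ref{kato}(ii) handles $v[0]$, $\mathcal R$, $w_1$ and $w_2$. Altogether
\[
y_N\lesssim\delta^c\min(1,N^{-1/4})\big(\mathfrak s_N+\delta N^{-1/2}+\delta^2N^{1/2-s}+\delta^2N^{1/2-s_p}\big)\lesssim\delta^c(\mathcal Y+\delta)\omega_N.
\]
Hence $\mathcal Y\lesssim\delta^{1+c}$, and
\begin{equation}\label{sN}
\mathfrak s_N\lesssim\delta^{1+c}N^{-3.8}\quad(N\le1),\qquad\mathfrak s_N\lesssim\delta^{1+c}N^{-s}\quad(N\ge1).
\end{equation}

\emph{Step 4. Closing the continuity argument.} For $N\ge1$ the estimate of $y_N$ also holds with the weight $|a_t|^{p-1}$, by Lemma \ref{weights}(a). Summing over $N$, the first term of $\mathcal D$ has integral $O(\delta^{2+c})$. By \eqref{point} and \eqref{four}, the integral of the rest is at most a multiple of $\sum_{M\ge1/2}\delta M^{-3}y_M\lesssim\delta^{2+c}$. So both sides of \eqref{force} are $O(\delta^{2+c})$.

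Let $b^L$ be the free wave with data $b[0]$. Since $s>\frac12$, Lemma \ref{kato}(iii) gives
\begin{equation}\label{free}
\|\partial(b-b^L)\|_{L^\infty L^2}+\|b-b^L\|_{L^pL^{2p}}\lesssim\sum_{N\ge2}N^{1/2}\mathfrak s_N+\delta^3\lesssim\delta^{1+c}.
\end{equation}
The bounds $E(a[0])\lesssim\delta^2$ and $\|\partial b^L\|_{L^\infty L^2}+\|b^L\|_{L^pL^{2p}}\lesssim\delta$ do not involve $C_0$. So \eqref{boot} improves when $C_0$ is large and $\delta$ is small. Thus $v$ is global, $E(v[t])\lesssim\delta^2$, and all the above estimates hold on every $I$.

\emph{Step 5. Proof of \eqref{small}.} Let $\mathcal J[f]=\iint(\Box f+F(f))(X\cdot\partial f+\varphi f)$. We have $|\Box v+F(v)|\lesssim|a|^p+\mathfrak l^p+|w_1|^{p-1}|v|$. If $\rho\le1/\delta$, this is $O(\delta^3)$ in $L^1L^2$ on a time interval of length $2\rho$, and \eqref{small} follows from Hardy's inequality.

Let $\rho\ge1/\delta$. Integrating by parts, we write $\mathcal J[f]=\mathcal J_0(f,f)+\iint C'|f|^{p+1}$, where
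\[
\mathcal J_0(f,f')=\iint\big(C^{\mu\mu'}\partial_\mu f\,\partial_{\mu'}f'+\tfrac12ff'\,\Box\varphi\big).
\]
The coefficients $C'$ and $C^{\mu\mu'}$ are linear in $\partial X$ and $\varphi$. The symmetric form $\mathcal J_0$ is bounded on $L^\infty\Hs^1$ uniformly in $\rho$, and it vanishes on pairs of free waves.

We compare $\mathcal J[v]$ with $\mathcal J[a]$. Since $\|v-a\|_{L^\infty L^{p+1}}\lesssim\delta$, the potential terms differ by $O(\delta^{1+2p/(p+1)})$. Replacing $a$ by $P_{\le1}v$ in $\mathcal J_0$ costs $O(\delta^3)$. What remains is
\[
\mathcal J_0(b,b)+2\mathcal J_0(v_{1/2}+v_1,b)+2\mathcal J_0(P_{\le1/4}v,b).
\]
The first two terms are $O(\delta^{2+c})$, by \eqref{free} and its analogue for $v_{1/2}$ and $v_1$. In the third term the Fourier supports are separated, so we gain a derivative on the coefficients and get $O(\delta^2/\rho)$.

Finally, replacing $(X,\varphi)$ by $\chi*(X,\varphi)$ changes $\mathcal J[a]$ by $O(\delta^2/\rho)$. For $I$ large the result equals $\iint(X\cdot\overline{g\,\partial a}+\varphi\,\overline{ga})$. This is $O(\delta^{2+c})$ by \eqref{force}, the bound on $\mathcal R'$ and Hardy's inequality.
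\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
We take $w_1=w_2=0$ above, so that $v=u$ after rescaling. Let $I_k$ be disjoint subintervals of $I$. We apply Lemma \ref{kato}(iii) to $1_{I_k}P_NS$. The increments of $\mathbf S_L(-t)P_{>N_0}u[t]$ over the $I_k$ then have $\ell^2(\Hs^1)$ norm at most a multiple of $\sum_{N>N_0}N^{1/2}\mathfrak s_N+\|\mathcal R\|_{L^1L^2}$. By \eqref{sN} this is bounded independently of $I$. Hence $\mathbf S_L(-t)P_{>N_0}u[t]$ converges in $\Hs^1$ as $t\to\pm\infty$, for every $N_0$. Since $\mathbf S_L(-t)u[t]$ is bounded, it has weak limits $(u_0^\pm,u_1^\pm)$, and these have the required property.
\end{proof}

\section{Completion of the Proof}\label{sec6}

We prove Theorem \ref{main} for positive times; negative times are symmetric. By interpolation we may assume $\frac7{10}\le s<\frac{p-1}4$. The upper bound is equivalent to
\begin{equation}\label{gap}
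\theta=(s_p-s)/\kappa_p>s-\tfrac12 .
\end{equation}

\paragraph{Splitting the solution} Let $\eps=\eps(p,s)$ be small. By moving a radial test function from $f_1$ to $f_2$, we may assume $\|f_1\|_{\Hs^{s_p}}<\eps$. Next we rescale so that a large frequency $N$ becomes $1$. As $N\to\infty$, the rescaled $P_{>1}f_2$ tends to zero in $\Hs^s\cap\Hs^{s_p}$. The energy of the rescaled $P_{\le1}f_2$ also tends to zero, by dominated convergence and $\|f\|_{L^{p+1}}^{p+1}\lesssim\|f\|_{\dot H^1}^2\|f\|_{\dot H^{s_p}}^{p-1}$. We approximate the latter part by a test function and rename the pieces. The data become $f_0+f_1+f_2$, where $f_1$ is radial, $f_0$ is smooth and supported in a ball $B(0,R)$, and
\[
E(f_0)\le1,\qquad\|f_1\|_{\Hs^{s_p}}<\eps,\qquad\|f_2\|_{\Hs^s\cap\Hs^{s_p}}<\eps.
\]
We translate the initial time to $t_0=2R$. It is enough to prove
\begin{equation}\label{goal}
\|u\|_{L^{2(p-1)}([t_0,\infty)\times\Rm^3)}\le C(R)
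\end{equation}
when $f_1$ and $f_2$ are test functions. Indeed, the difference of two such solutions solves a linear equation with a potential bounded in $L^2$. Proposition \ref{lin}(a) then lets us pass to the limit, and Proposition \ref{lin}(b) gives scattering.

For test data, $u$ is global and bounded on bounded time intervals \cite{jor}. The same holds for the radial solution $w_1$ to (CP1) with data $f_1$. Define $w_2$ and $v=u-w_1-w_2$ by
\[
\Box w_2+F(u)-F(w_1)-G(u-w_1-w_2,w_1,w_2)=0,\qquad w_2[t_0]=f_2.
\]
The non-linearity is Lipschitz in $w_2$ with constant $O((|u|+|w_1|)^{p-1})$. So $w_2$ and $v$ are global, locally bounded and locally in $H^2$, and $\Box v+G=0$.

By \eqref{G}, Proposition \ref{lin}(a) and continuity, the norms of $w_1$ in $Z^{s_p}$ and of $w_2$ in $Z^s\cap Z^{s_p}$ are $O(\eps)$. Here both are extended as free waves to $t<t_0$. Proposition \ref{absorb} gives $E(v[t])\lesssim1$. By \eqref{G} and finite speed of propagation, $v$ is supported in $|x|\le t-R$.

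\paragraph{Energy on hyperboloids} Let $\rho=e^\tau=(t^2-|x|^2)^{1/2}$ and regard $\tilde v=\rho v$ as a function of $\tau$ and of a point in hyperbolic space $\mathbb H^3$. On the support of $v$ we have $t/\rho\le\rho/R$. Since $\Box v=\rho^{-3}(\partial_\tau^2-\Delta_{\mathbb H^3}-1)\tilde v$, the natural energy is
\[
Q(\tau)=\int_{\mathbb H^3}\Big(\tfrac12\tilde v_\tau^2+\tfrac12|\nabla\tilde v|^2-\tfrac12\tilde v^2+e^{(3-p)\tau}V(\tilde v)\Big).
\]
In geodesic polar coordinates with radius $d$ we have $\int(\tilde v_d^2-\tilde v^2)\sinh^2d=\int|\partial_d(\tilde v\sinh d)|^2$. Hardy's inequality on the half line therefore gives
\begin{equation}\label{coer}
\int_{\mathbb H^3}\frac{\tilde v_\tau^2+|\nabla\tilde v|^2+\tilde v^2+e^{(3-p)\tau}|\tilde v|^{p+1}}{1+d^2}\lesssim Q(\tau).
\end{equation}

Let $\vartheta\ge0$ be an even bump function supported in $[-\frac1{100},\frac1{100}]$ with $\vartheta(0)>0$. Put $q=\vartheta*Q$ and $\tau_0=\log(100R)$. The bound $E(v[t])\lesssim1$ gives $q\lesssim R$ on $[\tau_0-1,\tau_0]$. As $p>3$, the energy identity yields, for $\tau_1\ge\tau_0$,
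\begin{equation}\label{qid}
q(\tau_1)-q(\tau_0)\le\iint(\vartheta*1_{[\tau_0,\tau_1]})(\tau)\,(\Box v+F(v))\,(tv_t+x\cdot\nabla v+v)\,dx\,dt.
\end{equation}

\paragraph{Localisation in Lorentz frames} A \emph{cell} is a ball $|(t'-\rho_j,x')|<\rho_j/100$ in coordinates $(t',x')$ obtained from $(t,x)$ by a boost. Let $\gamma_j$ be the Lorentz factor of this boost. A sufficiently fine maximal separated set in $\Rm_\tau\times\mathbb H^3$ gives a covering of the interior of the cone by cells, with bounded overlap. It also gives a partition of unity whose derivatives of order $k$ are $O(\rho_j^{-k})$ in the frame of each cell.

We only consider cells with $\rho_j\ge90R$ which meet the support of $v$. For these $\gamma_j\lesssim\rho_j/R$. Put
\[
E_j=\rho_j^{-1}\int_{0.8\rho_j}^{0.9\rho_j}\int_{|x'|\le0.4\rho_j}\left(|\partial'v|^2+\rho_j^{-2}v^2+|v|^{p+1}\right)dx'dt'.
\]
These domains have bounded overlap, and on them $-0.4\le\tau-\log\rho_j\le-0.1$. So \eqref{coer} gives
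\begin{equation}\label{sum}
\sum_{\tau'\le\log\rho_j\le\tau''}\frac{\rho_jE_j}{\log^2(2\gamma_j)}\lesssim\int_{\tau'-0.4}^{\tau''-0.1}q(\tau)\,d\tau.
\end{equation}

\begin{lemma}\label{local}
Fix a cell. Let $\mathcal U=\{t>0,\ \rho\ge\rho_j/2\}$ and $\mathcal K=\mathcal U\cap\{t'\le1.01\rho_j\}$. There are functions $\tilde w_i$ on $\Rm^4$, equal to $w_i$ on $\mathcal K$, such that $|\Box\tilde w_i|\lesssim|\tilde w_1|^p+|\tilde w_2|^p$ and, in the frame of the cell,
\[
\|\tilde w_1\|_{Z^{s_p}}\lesssim\eps\gamma_j^{1/2-s_p},\qquad\|\tilde w_2\|_{Z^s}\lesssim\eps\gamma_j^{s-1/2}.
\]
\end{lemma}

\begin{proof}
Let $w_i^L$ be the sum of the free wave with data $w_i[t_0]$ and the free wave
\[
\int_{t_0}^\infty|D|^{-1}\sin((t-t_1)|D|)\,(1_{\mathcal U^c}\Box w_i)(t_1)\,dt_1.
\]
In the original frame, $w_1^L$ is radial and $O(\eps)$ in $\Hs^{s_p}$, and $w_2^L$ is $O(\eps)$ in $\Hs^s$. The set $\mathcal U$ contains the future of each of its points. So $w_i=w_i^L+\Box^{-1}(1_{\mathcal U}\Box w_i)$ in $\mathcal U$, where $\Box^{-1}$ is the retarded solution operator.

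A boost preserves the $\Hs^{1/2}$ norm of a free wave and changes frequencies by a factor at most $2\gamma_j$. So $\tilde w_2^L=w_2^L$ has $\Hs^s$ norm $O(\eps\gamma_j^{s-1/2})$ in the new frame.

For $w_1^L$, multiply the data at $t'=1.01\rho_j$ by a cut-off equal to $1$ for $|x'|\le0.9\rho_j$ and to $0$ for $|x'|\ge0.95\rho_j$. The resulting free wave $\tilde w_1^L$ equals $w_1^L$ on $\mathcal K$. The linear map $w_1^L\mapsto\tilde w_1^L$, from the old frame to the new one, is bounded on $\Hs^{1/2}$. We claim that its norm on radial waves in $\Hs^1$ is $O(\gamma_j^{-1/2})$.

We may assume that $\gamma_j$ is large. A radial free wave of unit energy has the form $w=r^{-1}[f(t+r)-f(t-r)]$, where $r=|x|$ and $\|f'\|_{L^2}\lesssim1$. In particular $w^2\lesssim1/r$. On the support of the cut-off $r\sim\gamma_j\rho_j$, and the angle between $x$ and the direction of the boost is $O(1/\gamma_j)$. So the null covectors $d(t\pm r)$ have size $\sim\gamma_j^{\pm1}$ in the new frame, and
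\[
|\partial'w|\lesssim r^{-1}\big(\gamma_j|f'(t+r)|+\gamma_j^{-1}|f'(t-r)|\big)+|w|/\rho_j.
\]
The level sets of $t\pm r$ in this support are parts of spheres and have area $O(\rho_j^2)$. The co-area formula gives $\int(|\partial'w|^2+\rho_j^{-2}w^2)dx'\lesssim\gamma_j^{-1}$ there, which proves the claim. By interpolation, $\tilde w_1^L$ is $O(\eps\gamma_j^{1/2-s_p})$ in $\Hs^{s_p}$.

Now set $\tilde w_i=\tilde w_i^L+\Box^{-1}(1_{\mathcal K}\Box w_i)$. Then $\tilde w_i=w_i$ on $\mathcal K$, and $|\Box\tilde w_i|\lesssim1_{\mathcal K}(|w_1|+|w_2|)^{p-1}|\tilde w_i|$. The $L^2$ norm of this potential is small and Lorentz invariant. Proposition \ref{lin}(a) in the new frame finishes the proof.
\end{proof}

Choose a time $t'\in[0.8\rho_j,0.9\rho_j]$ at which the inner integral in $E_j$ is $O(E_j)$. Cut off the data of $v$ at this time between the radii $0.3\rho_j$ and $0.4\rho_j$, and solve $\Box v^j+G(v^j,\tilde w_1,\tilde w_2)=0$. The data of $v^j$ have energy $O(E_j)$, and $v^j=v$ on the cell by finite speed of propagation.

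The field $t\partial_t+x\cdot\nabla$ is Lorentz invariant and has size $O(\rho_j)$ in the frame of the cell. So Proposition \ref{absorb} shows that the cell contributes $O(\eta_j^c\rho_jE_j)$ to \eqref{qid}, provided that
\[
\eta_j=\eps\gamma_j^{1/2-s_p}+\eps\gamma_j^{s-1/2}E_j^\theta
\]
is small.

\paragraph{Growth of the energy} Using \eqref{gap}, fix $0<\eps_0<1-\kappa_p$ with $(1-2\eps_0)\theta>s-\frac12$. We claim that for a large constant $C_2$
\begin{equation}\label{qbound}
q(\tau)\le C_2Re^{\eps_0(\tau-\tau_0)},\qquad\tau\ge\tau_0-1.
\end{equation}
Suppose that this holds up to $\tau_1$. The cells which contribute to \eqref{qid} have $\tau_0-0.03\le\log\rho_j\le\tau_1+0.03$. For each of them \eqref{sum} gives
\[
E_j\lesssim_{C_2}\log^2(2\gamma_j)(\rho_j/R)^{\eps_0-1}\lesssim\gamma_j^{2\eps_0-1}.
\]
Hence $\eta_j\lesssim_{C_2}\eps\gamma_j^{-c}$. Summing over the cells with \eqref{sum}, we obtain
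\[
q(\tau)\le q(\tau_0)+C(C_2)\,\eps^c\int_{\tau_0-1}^\tau q,\qquad\tau_0\le\tau\le\tau_1.
\]
If $\eps$ is small, Gronwall's inequality improves \eqref{qbound}. The claim follows by continuity.

\paragraph{Global integral estimate} By \eqref{sum} and \eqref{qbound},
\begin{equation}\label{decay}
\sum_{\rho_j\sim2^nR}E_j\rho_j^{\kappa_p}\lesssim R^{\kappa_p}\,n^2\,2^{-(1-\kappa_p-\eps_0)n}.
\end{equation}
The data of $v^j$ are supported in a ball of radius $\rho_j$, so their $\Hs^{s_p}$ norm is $O((E_j\rho_j^{\kappa_p})^{1/2})$. This is small when $n\ge n_0(R)$. For such cells \eqref{G}, Proposition \ref{lin}(a) and continuity give
\[
\|v\|_{L^{2(p-1)}(\text{cell})}^2\lesssim E_j\rho_j^{\kappa_p}.
\]
The $L^{2(p-1)}$ norm is Lorentz invariant, and these bounds are summable by \eqref{decay}.

The rest of the support of $v$ lies in a region $|x|\le t\le C(R)$. There the bound $E(v[t])\lesssim1$ and the local theory control the $L^8$ norm of $v$, and hence its $L^{2(p-1)}$ norm. Since $w_1$ and $w_2$ are $O(\eps)$ in $L^{2(p-1)}$, we have proved \eqref{goal}, and with it Theorem \ref{main}.

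\end{document}
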